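\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[a4paper,margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\h}{\mathfrak h}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Quasiregular ellipticity of contact manifolds]{A sharp cohomological obstruction for quasiregular mappings from the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a closed contact manifold receives a nonconstant quasiregular mapping from the Heisenberg group, then its real cohomology algebra embeds into the cohomology of the Heisenberg Lie algebra. This gives sharp bounds for all Betti numbers, and it settles the contact versions of the Bonk--Heinonen conjecture and of Gromov's question on simply connected elliptic manifolds. The proof is a blow-down argument, in which Stokes' theorem trades an exact form for a term of smaller weight. The Maurer--Cartan equation then forces certain cup products to vanish, an obstruction with no Euclidean counterpart.
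\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A closed manifold is called quasiregularly elliptic if it receives a nonconstant quasiregular mapping from the Euclidean space of the same dimension. Deciding which manifolds have this property is a classical problem of geometric function theory. The first obstructions concerned the growth of the fundamental group, \cite{VSC}, and Gromov asked whether a simply connected closed manifold can fail to be elliptic, \cite{Gro}. Bonk and Heinonen bounded the Betti numbers in terms of the distortion and conjectured that the torus is extremal, \cite{BH}. Prywes proved the conjecture and thereby answered Gromov's question, \cite{Pry}. Heikkil\"a and Pankka then showed that the whole cohomology algebra embeds into the exterior algebra of the Euclidean space, \cite{HP}.

Quasiregular mappings of Carnot groups and of sub-Riemannian manifolds have been studied in \cite{HH,Dai,Vod,FLP,KMX2}, among other works. For contact manifolds the natural domain is the Heisenberg group. The ellipticity problem in this setting was taken up by F\"assler, Lukyanenko and Tyson, \cite{FLT}. They proved that the fundamental group of an elliptic contact $3$-manifold has growth of order at most four. To our knowledge, no cohomological obstruction was known, and every closed simply connected contact manifold might have been elliptic. The aim of the present work is to find this obstruction in its sharp form and in all dimensions.

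The Heisenberg group $\HH=\HH^n$ is the simply connected Lie group whose Lie algebra
\[
\h=V\oplus\R Z,\qquad V=\operatorname{span}\{X_1,\dots,X_{2n}\},
\]
has the nontrivial relations $[X_i,X_{n+i}]=Z$ for $1\le i\le n$. In the dual coframe $(\theta_1,\dots,\theta_{2n},\theta)$ the Maurer--Cartan equations are
\begin{equation}\label{MC}
d\theta_i=0,\qquad d\theta=-\omega,\qquad \omega=\sum_{i=1}^n\theta_i\wedge\theta_{n+i}.
\end{equation}
We denote by $H^*(\h)$ the cohomology algebra of the left invariant forms.

Our proof has a parallel in an argument of Corni, Essebei and Magnani, \cite[Lemma~7.1 and Theorem~7.2]{CEM}. They integrate a Maurer--Cartan equation of the Engel group over shrinking discs of a $C^1$ surface. The boundary of a disc has smaller degree than the disc, so Stokes' theorem leaves only an algebraic identity at the centre. We work at the opposite end of the scale, on balls where the integral $\lambda^{2n+2}$ of the Jacobian is very large. There the pullback of a form of weight $w$ has size $\lambda^w$. A primitive has smaller weight than its differential, so its contribution disappears in the limit. What remains is again an algebraic identity at a point.

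The main difference from the Euclidean theory is that the weight jumps by two between degrees $n$ and $n+1$. Weights are therefore not additive on the product of two classes of degree at most $n$ whose total degree exceeds $n$. Such a product depends on the derivative of the mapping in the direction $Z$, which need not exist. We handle it through \eqref{MC}, which expresses the vertical part of a closed form by horizontal derivatives. One more integration by parts shows that the product is smaller than expected by a factor $\lambda$, hence it must vanish in cohomology.

Throughout the paper, $M$ is a closed connected manifold of dimension $2n+1$, with a contact form $\vartheta$ and a smooth scalar product on $\xi=\ker\vartheta$. Cohomology has real coefficients. We can now state our main result.

\begin{theorem}\label{main}
If there exists a nonconstant quasiregular mapping $f:\HH^n\to M$, then there exists an injective homomorphism of graded algebras
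\[
H^*(M)\longrightarrow H^*(\h).
\]
\end{theorem}

The quotients of $\HH^n$ by lattices show that the target algebra cannot be made smaller. Contact structures that are not cooriented are covered as well, since $f$ lifts to any finite cover and $H^*(M)$ injects into the cohomology of the cover. We obtain Theorem~\ref{main} from a local estimate for the Jacobian $J_f$.

\begin{theorem}\label{local}
Suppose that the graded algebra $H^*(M)$ does not embed into $H^*(\h)$. Then for every $K$ there exists $A<\infty$ such that every $K$-quasiregular mapping $f:B(x,10r)\to M$, defined on a ball of $\HH^n$, satisfies
\[
\int_{B(x,r)}J_f\le A.
\]
\end{theorem}

Both theorems follow by joining Proposition~\ref{gehring}, Lemma~\ref{hunting} and Theorem~\ref{blowdown}. The overall plan is that of \cite{Pry,HP}: derive a reverse H\"older inequality from cohomology, take weak limits of normalized pullbacks, and evaluate them at a point. The forms we use come from Rumin's complex, \cite{Rum}. Their pullback by Sobolev mappings was studied by Kleiner, M\"uller and Xie, \cite{KMX1,KMX3}, and it has been applied to quasiconformal equivalence in \cite{PT}. For Lipschitz mappings between nilpotent groups, a related averaging of pullbacks appears in \cite{AY}.

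The first consequence contains the contact version of the Bonk--Heinonen conjecture.

\begin{corollary}\label{betti}
Suppose that $M$ receives a nonconstant quasiregular mapping from $\HH^n$. Then
\[
b_k(M)=b_{2n+1-k}(M)\le\binom{2n}{k}-\binom{2n}{k-2}\qquad\text{for }0\le k\le n,
\]
and these bounds are sharp. Moreover, a product of classes of degree at most $n$ vanishes whenever its total degree exceeds $n$.
\end{corollary}

In particular, for every $n\ge2$ there are closed simply connected contact manifolds that are not elliptic, see Section~\ref{sect:examples}. In dimension three we exclude the flat manifolds, which the growth of the fundamental group does not detect.

\begin{corollary}\label{three}
A closed contact $3$-manifold that receives a nonconstant quasiregular mapping from $\HH^1$ is finitely covered by $S^3$, by $S^2\times S^1$, or by a Heisenberg nilmanifold. Every quasiregular mapping from $\HH^1$ to the roto-translation group is constant.
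\end{corollary}

The nonexistence of quasiconformal homeomorphisms between these two groups was proved in \cite{FKL}. The last corollary concerns the uniformly quasiregular mappings of \cite{FLP}, namely the self-mappings whose iterates are all $K$-quasiregular with the same $K$. For the Riemannian case, see \cite{Kan}.

\begin{corollary}\label{uqr}
If $M$ has a uniformly quasiregular self-mapping of degree at least two, then $H^*(M)$ embeds into $H^*(\h)$.
\end{corollary}

We do not claim a converse to Theorem~\ref{main}, and we do not decide whether $S^2\times S^1$ occurs in Corollary~\ref{three}. General Carnot groups are not treated, since the proof uses the fact that each $H^k(\h)$ has a single weight.

\section{Preliminaries}

This section has three parts, devoted to the domain, to the target and to the mappings. We set $N=2n+1$ and $Q=2n+2$.

\subsection{Basic facts on the Heisenberg group}

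We identify $\HH$ with $\h$, with product $gh=g+h+\frac12[g,h]$. We write $h=h'+h_0Z$ with $h'\in V$, so that the dilations are $\delta_th=th'+t^2h_0Z$. Balls refer to the Carnot--Carath\'eodory distance, and $B_r=B(0,r)$. The form $\theta\wedge(d\theta)^n$ fixes the orientation and the Haar measure. The right invariant vector field that agrees with $X_i$ at the origin is denoted by $X_i^R$.

Every $k$-form on an open set of $\HH$ can be written as
\[
a=a_H+\theta\wedge a_T,
\]
where $a_H$ takes values in $\Lambda^kV^*$ and $a_T$ in $\Lambda^{k-1}V^*$. The two summands have \emph{weights} $k$ and $k+1$. This notion is dual to the degree of multivectors used in \cite{CEM}. With $d_H=\sum_i\theta_i\wedge X_i$, equations \eqref{MC} give
\begin{equation}\label{d}
da=(d_Ha_H-\omega\wedge a_T)+\theta\wedge(Za_H-d_Ha_T).
\end{equation}
We recall the following fact of symplectic linear algebra:
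\begin{equation}\label{lef}
\omega\wedge:\Lambda^jV^*\to\Lambda^{j+2}V^*\quad\text{is injective for }j\le n-1\text{ and surjective for }j\ge n-1.
\end{equation}
If $a$ is closed and $1\le k\le n$, then $\omega\wedge a_T=d_Ha_H$ can be solved for $a_T$. Hence there are constant linear maps $C_i$ such that
\begin{equation}\label{aT}
a_T=\sum_{i=1}^{2n}C_iX_ia_H .
\end{equation}

Let us define
\[
w(k)=\begin{cases}k&k\le n,\\ k+1&k>n,\end{cases}
\qquad
E^k=\begin{cases}\Lambda^kV^*&k\le n,\\ \{\theta\wedge e:\ e\in\Lambda^{k-1}V^*,\ \omega\wedge e=0\}&k>n.\end{cases}
\]
By \eqref{d}, a left invariant form is closed if and only if $\omega\wedge a_T=0$, and the exact ones are those in $\omega\wedge\Lambda V^*$. By \eqref{lef}, the elements of $E^k$ are closed and represent every class of $H^k(\h)$. Moreover $H^k(\h)=\Lambda^kV^*/(\omega\wedge\Lambda^{k-2}V^*)$ for $k\le n$, and every element of $\Lambda^kV^*$ is exact for $k>n$. Poincar\'e duality for $H^*(\h)$ says that a closed left invariant $k$-form $e$ is exact if and only if $e\wedge\zeta=0$ for all $\zeta\in E^{N-k}$.

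\subsection{Adapted forms on contact manifolds}

We orient $M$ by $\Omega=\vartheta\wedge(d\vartheta)^n$. A \emph{Darboux chart} is a diffeomorphism $\Psi$ from an open set of $\HH$ onto an open set of $M$ such that $\Psi^*\vartheta=\theta$. Such charts cover $M$, and they are locally bi-Lipschitz for the Carnot--Carath\'eodory distances.

\begin{definition}
A smooth form on $M$ is \emph{vertical} if its restriction to $\xi$ vanishes, that is, if it can be written as $\vartheta\wedge\alpha'$. A smooth $k$-form is \emph{adapted} if either $k\le n$, or $k>n$ and the form is vertical. We use the same terms on $\HH$.
\end{definition}

The first part of the next lemma is due to Rumin, \cite{Rum}. The second is a contact version of the decomposition into Cartan forms of \cite{HIMO}.

\begin{lemma}\label{adapted}
The following statements hold.
\begin{enumerate}
\item For every $k$-form $\gamma$ on $M$ with $k>n$ there is a form $\gamma_1$ such that $\gamma-d\gamma_1$ is vertical. It can be chosen to vanish on every open set where $\gamma$ is vertical.
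\item If $H^k(M)\ne0$ for some $0<k<N$, then $\Omega$ is a finite sum of products $\alpha\wedge\beta$, where $\alpha$ and $\beta$ are closed adapted forms and $1\le\deg\alpha\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{lef}, the bundle map $d\vartheta\wedge:\Lambda^{k-2}\xi^*\to\Lambda^k\xi^*$ has a smooth right inverse. We apply it to $\gamma|_\xi$, extend the result to a form $\gamma_0$ on $M$, and set $\gamma_1=\vartheta\wedge\gamma_0$. Then $d\gamma_1|_\xi=\gamma|_\xi$, which proves (1).

By Poincar\'e duality and (1), there are closed adapted forms $\alpha,\beta$ with $1\le\deg\alpha\le n$ and $\int_M\alpha\wedge\beta=\int_M\Omega$. Thus $\Omega=\alpha\wedge\beta+d\gamma$, and by (1) we may assume that the $2n$-form $\gamma$ is vertical.

In a Darboux chart, the bundle of vertical $2n$-forms is spanned by the closed forms in $\theta\wedge\Lambda^{2n-1}V^*$. Near a given point, each of them is the differential of a form $\eta$. We multiply $\eta$ by a cutoff function equal to one near the point, differentiate, and correct the result by (1). This gives a closed vertical form on $M$ that agrees with the original one near the point. By compactness and a partition of unity, $\gamma=\sum_iu_i\beta_i$ with smooth functions $u_i$ and closed vertical forms $\beta_i$. Therefore $d\gamma=\sum_idu_i\wedge\beta_i$, and (2) follows.
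\end{proof}

\subsection{Quasiregular mappings and their pullback}

Let $U\subset\HH$ be open. Let $f:U\to M$ be a continuous mapping that, read in Darboux charts, belongs to the Sobolev class $W^{1,Q}_{\rm loc}$ of mappings between Heisenberg groups. At almost every $x$ it has a horizontal differential $Df(x):V\to\xi_{f(x)}$, and there is a number $\mu(x)$ such that $(Df)^*d\vartheta=\mu\,d\theta$ on $V$. The Jacobian is $J_f=\mu^{n+1}$. We have $|\mu|\le C|Df|^2$ and $|J_f|\le C|Df|^Q$.

\begin{definition}
The mapping $f$ is \emph{$K$-quasiregular} if $|Df|^Q\le KJ_f$ almost everywhere.
\end{definition}

Precomposition with left translations and dilations preserves both $K$ and the integral of the Jacobian over corresponding sets. For even $n$, the sign of $J_f$ is reversed by changing $\vartheta$ into $-\vartheta$, so the sign convention is no restriction. We need two known local properties, see \cite{Dai,Vod} and \cite[Section~5]{KMX2}.

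\begin{theorem}\label{known}
Let $f:U\to M$ be quasiregular. On each compact subset of $U$ we have $|Df|\in L^p$ for some $p>Q$. Furthermore, $f$ is Pansu differentiable at almost every $x$. This means that there are a Darboux chart $\Psi$ with $\Psi(0)=f(x)$ and a linear map $L:V\to V$ with $Df(x)=d\Psi_0\circ L$, such that
\[
\delta_{1/\rho}\Psi^{-1}\big(f(x\,\delta_\rho h)\big)\longrightarrow Lh'+\mu(x)h_0Z\qquad\text{as }\rho\to0,
\]
uniformly for $h\in B_1$.
\end{theorem}

\begin{definition}
The \emph{Pansu pullback} of an adapted $k$-form $\alpha$ on $M$ is
\[
f^\#\alpha=\begin{cases}(Df)^*\alpha&\text{if }k\le n,\\ \mu\,\theta\wedge(Df)^*\alpha'&\text{if }k>n\text{ and }\alpha=\vartheta\wedge\alpha',\end{cases}
\]
where $(Df)^*$ takes values in $\Lambda V^*$.
\end{definition}

The definition immediately gives
\begin{equation}\label{size}
|f^\#\alpha|\le C_\alpha|Df|^{w(k)}\qquad\text{and}\qquad f^\#\Omega=J_f\,\theta\wedge(d\theta)^n .
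\end{equation}
If $\alpha$ is also closed, then $f^\#\alpha$ takes values in $E^k$. Indeed, for $k>n$ the restriction of $d\alpha=0$ to $\xi$ is $d\vartheta\wedge\alpha'=0$, whence $\omega\wedge\mu\,(Df)^*\alpha'=0$.

The next proposition allows us to apply Stokes' theorem only to smooth forms. It is a variant, for mappings into $M$, of the approximation theorem of \cite{KMX1}. Its proof is given in Section~\ref{appendix}.

\begin{proposition}\label{approx}
Let $f:U\to M$ be quasiregular and let $U'\Subset U$ be open. For small $\rho>0$ there are smooth mappings $f_\rho:U'\to M$, converging uniformly to $f$, such that for every adapted $k$-form $\alpha$ we have
\begin{align*}
(f_\rho^*\alpha)_H&\to f^\#\alpha\quad\text{in }L^{Q/k}(U')&&\text{if }1\le k\le n,\\
f_\rho^*\alpha&\to f^\#\alpha\quad\text{in }L^{Q/(k+1)}(U')&&\text{if }k>n.
\end{align*}
\end{proposition}

In particular, if $\alpha$ is an adapted $k$-form on $M$ and $\sigma$ is an adapted $(N-k)$-form with compact support in $U'$, then
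\begin{equation}\label{pair}
\int f_\rho^*\alpha\wedge\sigma\longrightarrow\int f^\#\alpha\wedge\sigma .
\end{equation}
For $k\le n$ this holds because $\sigma$ is vertical, so that only $(f_\rho^*\alpha)_H$ enters the integral.

\section{Some general estimates for closed forms in the Heisenberg group}

The tool of this section is a local homotopy formula, whose estimates involve only the horizontal part of a closed form. Operators of this kind for Rumin's complex were constructed in \cite{BFP}. We give a direct construction in the degrees that we need.

For a vector valued function $u$ and a matrix valued kernel $\kappa\in C_c^\infty(B_1)$, we set
\[
(u\star\kappa_t)(x)=\int\kappa(h)\,u(x\,\delta_th)\,dh .
\]
A change of variables and an integration by parts give
\begin{equation}\label{parts}
X_i(u\star\kappa_t)=-t^{-1}\,u\star(X_i^R\kappa)_t,\qquad (X_iu)\star\kappa_t=-t^{-1}\,u\star(X_i\kappa)_t ,
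\end{equation}
and the kernels $X_i^R\kappa$ and $X_i\kappa$ have integral zero. Young's inequality yields
\begin{equation}\label{young}
\|u\star\kappa_t\|_r\le C\,t^{-Q(1/p-1/r)}\|u\|_p\qquad\text{for }1\le p\le r\le\infty.
\end{equation}
We also use the boundedness of singular integrals on homogeneous groups, \cite[Chapter~XIII, Section~5]{Ste}. It states that if $\int\kappa=0$ and $1<p<\infty$, then
\begin{equation}\label{CZ}
\Big\|\int_{t_0}^{t_1}u\star\kappa_t\,\frac{dt}t\Big\|_p\le C\|u\|_p ,
\end{equation}
with $C$ independent of $0<t_0<t_1$.

\begin{theorem}\label{homotopy}
Let $1\le k\le n$. There is a kernel $\kappa\in C_c^\infty(B_1;\operatorname{End}\Lambda^kV^*)$, whose integral is the identity, with the following property. For every smooth closed $k$-form $a$ on $B_2$ and every $0<\eps\le1$, there are smooth forms $s$ and $\tau$ on $B_1$ such that
\[
a=s+d\tau,\qquad s_H=a_H\star\kappa_\eps .
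\]
If $1<p\le r<\infty$ and $1/p-1/r<1/Q$, then for all $i$
\begin{align}
\|s\|_\infty+\|X_is_H\|_\infty&\le C_\eps\|a_H\|_1,\label{e1}\\
\|\tau_H\|_r&\le C\,\eps^{1-Q(1/p-1/r)}\|a_H\|_p,\label{e2}\\
\|\tau_T\|_p+\|X_i\tau_H\|_p&\le C\|a_H\|_p .\label{e3}
\end{align}
The norms on the left are taken on $B_1$ and those on the right on $B_2$. The constant $C$ depends only on $n,p,r$.
\end{theorem}

\begin{proof}
Let $R_g(x)=xg$. Then $R_g^*\theta_i=\theta_i$ and $R_g^*\theta=\theta+\ell_g$, where $\ell_g=-\omega(g',\cdot)\in V^*$. Hence for any form $b$
\begin{equation}\label{right}
(R_g^*b)_H=(b_H+\ell_g\wedge b_T)\circ R_g,\qquad (R_g^*b)_T=b_T\circ R_g .
\end{equation}
The velocity of the curve $t\mapsto x\,\delta_th$ is the left invariant vector field $W=h'+2th_0Z$. Since $a$ is closed, Cartan's formula gives
\[
\frac{d}{dt}R_{\delta_th}^*a=d\big(R_{\delta_th}^*\,\iota_Wa\big).
\]
We fix $\varphi\in C_c^\infty(B_1)$ with integral one. Then $a=s+d\tau$ on $B_1$, where
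\[
s=\int R^*_{\delta_\eps h}a\;\varphi(h)\,dh,\qquad
\tau=-\int_0^\eps\!\!\int R^*_{\delta_th}\iota_Wa\;\varphi(h)\,dh\,dt .
\]
We have $\iota_Wa=\iota_{h'}a_H+2th_0\,a_T-\theta\wedge\iota_{h'}a_T$ and $\ell_{\delta_th}=t\ell_h$. Therefore \eqref{right} gives
\begin{align*}
s_H&=a_H\star\varphi_\eps+\eps\,a_T\star\kappa^1_\eps,& s_T&=a_T\star\varphi_\eps,\\
\tau_H&=\int_0^\eps\big(a_H\star\kappa^2_t+t\,a_T\star\kappa^3_t\big)\,dt,&\tau_T&=\int_0^\eps a_T\star\kappa^4_t\,dt,
\end{align*}
where each $\kappa^j$ is the product of $\varphi$ with a fixed matrix of polynomials.

We now use the Maurer--Cartan equation. By \eqref{aT} and \eqref{parts}, each convolution of $a_T$ at scale $t$ equals $t^{-1}$ times a convolution of $a_H$ with a kernel of integral zero. Thus
\[
s_H=a_H\star\kappa_\eps,\quad s_T=\eps^{-1}a_H\star\kappa^5_\eps,\quad
\tau_H=\int_0^\eps a_H\star\kappa^6_t\,dt,\quad \tau_T=\int_0^\eps a_H\star\kappa^7_t\,\frac{dt}t,
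\]
where $\int\kappa$ is the identity and $\int\kappa^7=0$. By \eqref{parts}, also $X_i\tau_H$ has the same form as $\tau_T$. These last integrals converge at $t=0$ because $a$ is smooth. We extend $a_H$ by zero outside $B_2$, which does not affect the values on $B_1$. Then \eqref{e1} and \eqref{e2} follow from \eqref{parts} and \eqref{young}, while \eqref{e3} follows from \eqref{CZ}.
\end{proof}

\section{Higher integrability of the Jacobian}

The exponent in Theorem~\ref{known} comes with estimates only where $f$ has small oscillation. Following the idea of \cite{Pry}, we show that cohomology in an intermediate degree gives an estimate on all balls.

\begin{proposition}\label{gehring}
Suppose that $H^k(M)\neq0$ for some $0<k<N$. For every $K$ there are $P>Q$ and $C$ such that every $K$-quasiregular mapping $f:B_4\to M$ satisfies
\[
\|Df\|_{L^P(B_2)}\le C\,\|Df\|_{L^Q(B_4)} .
\]
\end{proposition}

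\begin{proof}
Let $q=Q-1/2$. We first prove that
\begin{equation}\label{RH}
\int_{B_{1/2}}|Df|^Q\le C\,\|Df\|_{L^q(B_2)}^Q
\end{equation}
for every $K$-quasiregular mapping defined near $\overline{B_2}$. We fix $\psi\in C_c^\infty(B_1)$ with $\psi\ge0$ and $\psi=1$ on $B_{1/2}$. By \eqref{size} and \eqref{pair},
\[
\int_{B_{1/2}}|Df|^Q\le K\int\psi J_f=K\lim_{\rho\to0}\int\psi\,f_\rho^*\Omega .
\]
By Lemma~\ref{adapted}(2), it suffices to estimate $\int\psi\,a\wedge b$, where $a=f_\rho^*\alpha$ and $b=f_\rho^*\beta$. Here $\alpha$ and $\beta$ are closed adapted forms of degrees $k$ and $N-k$, with $1\le k\le n$. We apply Theorem~\ref{homotopy} to $a$ with $\eps=1$. Since $b$ is closed, Stokes' theorem gives
\[
\int\psi\,a\wedge b=\int\psi\,s\wedge b-\int d\psi\wedge\tau\wedge b .
\]
Consequently
\[
\Big|\int\psi\,a\wedge b\Big|\le C\|a_H\|_1\|b\|_1+C\int_{B_1}|\tau_H||b|+C\int_{B_1}|\tau_T||b_H| .
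\]
By Proposition~\ref{approx}, as $\rho\to0$ we have $a_H\to f^\#\alpha$ in $L^{Q/k}$, while $b\to f^\#\beta$ and $b_H\to0$ in the dual space $L^{Q/(Q-k)}$. Thus the last integral tends to zero, by \eqref{e3}.

For the middle integral, let $p=q/k$ and let $r$ be the exponent dual to $q/(Q-k)$. Then
\[
\frac1p-\frac1r=\frac Qq-1=\frac1{2Q-1}<\frac1Q ,
\]
so that \eqref{e2} applies. We obtain
\[
\limsup_{\rho\to0}\Big|\int\psi\,a\wedge b\Big|\le C\|f^\#\alpha\|_{q/k}\|f^\#\beta\|_{q/(Q-k)}\le C\|Df\|_{L^q(B_2)}^Q ,
\]
and \eqref{RH} is proved.

Composing $f$ with translations and dilations, we get
\[
\Big(\fint_B|Df|^Q\Big)^{1/Q}\le C\Big(\fint_{4B}|Df|^q\Big)^{1/q}
\]
for all balls $B$ with $5B\subset B_4$. Gehring's lemma in doubling metric spaces, \cite{ZG} and \cite[Theorem~3.22]{BB}, states that such an inequality with $q<Q$ implies a local $L^P$ estimate in terms of the $L^Q$ norm, for some $P>Q$. The exponent and the constant depend only on the constants above. Covering $B_2$ by finitely many small balls, we reach the conclusion.
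\end{proof}

\section{Examples and non-existence results}\label{sect:examples}

In this section we deduce the corollaries from Theorems~\ref{main} and~\ref{local}. The proofs of these theorems, in Section~\ref{sect:blowdown}, do not use the present section.

\subsection{Betti numbers and products}

\begin{proof}[Proof of Corollary~\ref{betti}]
For $k\le n$, property \eqref{lef} gives $\dim H^k(\h)=\binom{2n}k-\binom{2n}{k-2}$. The classes of degree at most $n$ are represented in $\Lambda V^*$, and the elements of $\Lambda^kV^*$ are exact for $k>n$. Both restrictions then follow from Theorem~\ref{main} and Poincar\'e duality. If $\Gamma$ is a lattice of $\HH$, the projection $\HH\to\Gamma\backslash\HH$ is a local isometry, and $H^*(\Gamma\backslash\HH)\cong H^*(\h)$ by Nomizu's theorem, \cite{Nom}. Hence all the bounds are attained at once.
\end{proof}

For $n\ge2$, the connected sum of $m$ copies of $S^n\times S^{n+1}$ is simply connected. It is stably parallelizable, so it has an almost contact structure, and hence a contact structure, \cite{BEM}. If $m>\binom{2n}n-\binom{2n}{n-2}$, then it is not elliptic for any contact structure. In dimension five this happens as soon as $m\ge6$.

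The vanishing of products is an independent obstruction. The manifold $S^2\times S^2\times S^1$ carries contact structures, again by \cite{BEM}. Its fundamental group is $\mathbb Z$, and its Betti numbers satisfy the bounds of Corollary~\ref{betti}. As a branched quotient of the $5$-torus, it is elliptic in the Riemannian sense. However, its cohomology is generated in degrees at most two, so every quasiregular mapping from $\HH^2$ to it is constant.

\subsection{Dimension three and self-mappings}

\begin{proof}[Proof of Corollary~\ref{three}]
By \cite{FLT}, the group $\pi_1(M)$ has growth of order at most four. It is then virtually nilpotent, by Gromov's theorem. By geometrization, $M$ is finitely covered by $S^3$, $S^2\times S^1$, $T^3$ or a Heisenberg nilmanifold, see \cite[Section~1.11]{AFW}. The mapping lifts to this cover, and the torus is excluded because $b_1(T^3)=3>2$.

The roto-translation group is covered by $\R^3$ with the contact form $\cos z\,dx+\sin z\,dy$, and both spaces cover a contact $3$-torus by local isometries. A nonconstant quasiregular mapping into either of them would give one into the torus.
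\end{proof}

\begin{proof}[Proof of Corollary~\ref{uqr}]
Suppose that there is no embedding. We cover $M$ by finitely many sets $\Psi(B(x,r))$, where $\Psi$ is a Darboux chart defined near the closure of $B(x,10r)$. By Theorem~\ref{local}, the integral of the Jacobian over $M$ is bounded on the family of all $K$-quasiregular self-mappings. By the change of variables formula for quasiregular mappings, \cite{Dai,Vod}, this integral is the degree times $\int_M\Omega$. Hence the iterates of a uniformly quasiregular mapping have bounded degree, a contradiction.
\end{proof}

\section{Blow-down in the Heisenberg group}\label{sect:blowdown}

We start with the choice of the balls. The next statement is a local form of Rickman's Hunting Lemma, compare with \cite{BPC}.

\begin{lemma}\label{hunting}
There is $D=D(n)$ with the following property. If $J\ge0$ is locally integrable on $B(x,10r)$ and $\int_{B(x,r)}J>0$, then there is a ball $B$ with $4B\subset B(x,8r)$ such that
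\[
\int_BJ\ge\int_{B(x,r)}J\qquad\text{and}\qquad\int_{4B}J\le D\int_BJ .
\]
\end{lemma}

\begin{proof}
We choose $D$ such that every ball of radius $4t$ is covered by $D$ balls of radius $t/2$ centred in it. We start from $B^0=B(x,r)$. If the second inequality fails for $B^i$, then some ball $B^{i+1}$ of half the radius, centred in $4B^i$, carries a larger integral than $B^i$. The centre of $B^i$ is within distance $8r(1-2^{-i})$ of $x$, so $4B^i\subset B(x,8r)$. Since $J$ is integrable on $B(x,8r)$ and the radii tend to zero, the process must stop.
\end{proof}

Our goal is the following theorem.

\begin{theorem}[Blow-down]\label{blowdown}
Let $f_j:B_4\to M$ be $K$-quasiregular mappings such that
\[
\lambda_j^Q:=\int_{B_1}J_{f_j}\longrightarrow\infty\qquad\text{and}\qquad\int_{B_4}J_{f_j}\le D\lambda_j^Q .
\]
Then the graded algebra $H^*(M)$ embeds into $H^*(\h)$.
\end{theorem}

If $M$ has cohomology only in degrees $0$ and $N$, the conclusion is trivial. We may then assume that Proposition~\ref{gehring} applies, so that
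\begin{equation}\label{bound}
\|Df_j\|_{L^P(B_2)}\le C\lambda_j\qquad\text{with }P>Q .
\end{equation}
By Lemma~\ref{adapted}(1), every class $c\in H^k(M)$ has a closed adapted representative $\alpha_c$. We choose it linearly in $c$, with $\alpha_{[\Omega]}=\Omega$. By \eqref{size} and \eqref{bound}, after passing to a subsequence we have the weak limits
\begin{equation}\label{weak}
\lambda_j^{-w(k)}f_j^\#\alpha_c\rightharpoonup\bar c\qquad\text{in }L^{P/w(k)}(B_2;E^k)
\end{equation}
for all $c\in H^k(M)$ and $1\le k\le N$. Notice that $P/w(k)>1$ also for $k=N$. In degree zero we set $\bar 1=1$. By the definition of $\lambda_j$,
\begin{equation}\label{top}
\int_{B_1}\overline{[\Omega]}=1 .
\end{equation}

To each $\psi\in C_c^\infty(B_1)$ and $\zeta\in E^m$ we associate the test form
\[
\sigma=\begin{cases}\psi\zeta&\text{if }m\ne n,\\ \psi\zeta+\theta\wedge\chi&\text{if }m=n,\end{cases}
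\]
where $\chi$ is the unique solution of $\omega\wedge\chi=d_H(\psi\zeta)$, given by \eqref{lef}. Both $\sigma$ and $d\sigma$ are adapted. This is clear for $m<n$. It follows from \eqref{d} for $m=n$, and from $d\sigma=d\psi\wedge\zeta$ for $m>n$.

We denote by $f_{j,\rho}$ the approximations of $f_j$ on $B_2$ given by Proposition~\ref{approx}. In the next lemma, Stokes' theorem and the drop of the weight show that exact forms leave no trace in the limit.

\begin{lemma}\label{stokes}
Let $\alpha$ be any smooth closed form in the class $c\in H^k(M)$, with $k\ge1$. Let $\sigma$ be associated with $\psi$ and $\zeta\in E^{N-k}$. Then the limit
\[
T_j(\alpha)=\lim_{\rho\to0}\int f_{j,\rho}^*\alpha\wedge\sigma
\]
exists, and
\[
\lambda_j^{-w(k)}\,T_j(\alpha)\longrightarrow\int\psi\,\bar c\wedge\zeta\qquad\text{as }j\to\infty.
\]
\end{lemma}

\begin{proof}
We write $\alpha=\alpha_c+d\gamma$. By Lemma~\ref{adapted}(1), we may assume that $\gamma$ is adapted. Stokes' theorem gives
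\[
\int f_{j,\rho}^*\alpha\wedge\sigma=\int f_{j,\rho}^*\alpha_c\wedge\sigma\pm\int f_{j,\rho}^*\gamma\wedge d\sigma .
\]
Since $\sigma$ and $d\sigma$ are adapted, \eqref{pair} applies to both terms, and
\[
T_j(\alpha)=\int\psi\,f_j^\#\alpha_c\wedge\zeta\pm\int f_j^\#\gamma\wedge d\sigma .
\]
When $N-k=n$, the term $\theta\wedge\chi$ does not contribute to the first integral because $f_j^\#\alpha_c$ is a multiple of $\theta$. By \eqref{size} and \eqref{bound}, the last integral is $O(\lambda_j^{w(k-1)})$. Since $w(k-1)<w(k)$, the claim follows from \eqref{weak}.
\end{proof}

We can now show that the weak limits are multiplicative in cohomology.

\begin{proposition}\label{mult}
Let $c\in H^k(M)$ and $c'\in H^l(M)$. For almost every $x\in B_1$, we have
\[
\big[\,\overline{cc'}(x)\big]=\big[\bar c(x)\big]\,\big[\bar c'(x)\big]\qquad\text{in }H^{k+l}(\h).
\]
\end{proposition}

\begin{proof}
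We may assume that $1\le k\le l$ and $k+l\le N$, so that $k\le n$. By Poincar\'e duality in $H^*(\h)$, it suffices to prove that
\begin{equation}\label{goal}
\int\psi\,\overline{cc'}\wedge\zeta=\int\psi\,\bar c\wedge\bar c'\wedge\zeta
\end{equation}
for all $\psi\in C_c^\infty(B_1)$ and $\zeta\in E^{N-k-l}$. Let $\sigma$ be the associated test form and set $T_j=T_j(\alpha_c\wedge\alpha_{c'})$. By Lemma~\ref{stokes}, the left-hand side of \eqref{goal} is the limit of $\lambda_j^{-w(k+l)}T_j$.

We put
\[
a=f_{j,\rho}^*\alpha_c,\qquad b=f_{j,\rho}^*\alpha_{c'},\qquad u_j=f_j^\#\alpha_c,\qquad v_j=f_j^\#\alpha_{c'} .
\]
By \eqref{size} and \eqref{bound},
\begin{equation}\label{uv}
\|u_j\|_{Q/k}\le C\lambda_j^k,\qquad\|v_j\|_{Q/w(l)}\le C\lambda_j^{w(l)} .
\end{equation}
H\"older's inequality applies to these two exponents, since $k+w(l)\le Q$. We decompose $a=s+d\tau$ by Theorem~\ref{homotopy}. As $b$ is closed, Stokes' theorem gives
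\begin{equation}\label{split}
\int a\wedge b\wedge\sigma=\int s\wedge b\wedge\sigma\pm\int\tau\wedge b\wedge d\sigma .
\end{equation}
We distinguish two cases.

\smallskip
\emph{Case 1: either $k+l\le n$ or $l>n$.} Here $w(k+l)=k+w(l)$ and $\sigma=\psi\zeta$.

If $k+l\le n$, then $\sigma$ and $d\sigma$ are vertical. Only $s_H$, $\tau_H$ and $b_H$ appear in \eqref{split}, and $b_H\to v_j$ in $L^{Q/l}$ as $\rho\to0$.

If $l>n$, then $b\to v_j$ and $b_H\to0$ in $L^{Q/w(l)}$. The forms $s_T$ and $\tau_T$ are multiplied only by $b_H$. They stay bounded in $L^{Q/k}$ by \eqref{e1} and \eqref{e3}, so their contribution tends to zero with $\rho$.

In both situations we let $\rho\to0$ in \eqref{split}. Using \eqref{e2} with $r=p=Q/k$ and then \eqref{uv}, we get
\[
\Big|T_j-\int\psi\,(u_j\star\kappa_\eps)\wedge v_j\wedge\zeta\Big|\le C\eps\,\lambda_j^{w(k+l)},
\]
with $C$ independent of $j$ and $\eps$. For fixed $\eps$, the functions $\lambda_j^{-k}u_j\star\kappa_\eps$ are equicontinuous on $B_1$, and they converge pointwise to $\bar c\star\kappa_\eps$ by \eqref{weak}. Hence they converge uniformly. Since $\lambda_j^{-w(l)}v_j$ converges weakly to $\bar c'$, we obtain
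\[
\Big|\int\psi\,\overline{cc'}\wedge\zeta-\int\psi\,(\bar c\star\kappa_\eps)\wedge\bar c'\wedge\zeta\Big|\le C\eps .
\]
The integral of $\kappa$ is the identity, so $\bar c\star\kappa_\eps\to\bar c$ in $L^{Q/k}(B_1)$ as $\eps\to0$. This proves \eqref{goal}.

\smallskip
\emph{Case 2: $l\le n<k+l$.} Now $w(k+l)=k+l+1$. The three forms $\bar c$, $\bar c'$ and $\zeta$ take values in $\Lambda V^*$ and have total degree $2n+1$. Thus the right-hand side of \eqref{goal} is zero, and it suffices to show that
\begin{equation}\label{gain}
|T_j|\le C\lambda_j^{k+l}.
\end{equation}
We take $\eps=1$ and insert $b=b_H+\theta\wedge b_T$ in \eqref{split}. The terms containing $b_H$ are bounded by
\[
C\big(\|s\|_{Q/k}+\|\tau\|_{Q/k}\big)\|b_H\|_{Q/l} .
\]
The terms containing $\theta\wedge b_T$ involve only the horizontal parts $s_H$ and $\tau_H$. The form $b$ is closed and has degree at most $n$, so \eqref{aT} gives $b_T=\sum_iC_iX_ib_H$. We integrate by parts, using the compact support of $\sigma$. These terms are then bounded by
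\[
C\Big(\|s_H\|_{Q/k}+\|\tau_H\|_{Q/k}+\sum_i\big(\|X_is_H\|_{Q/k}+\|X_i\tau_H\|_{Q/k}\big)\Big)\|b_H\|_{Q/l} .
\]
By \eqref{e1}, \eqref{e2} and \eqref{e3}, we conclude that
\[
\Big|\int a\wedge b\wedge\sigma\Big|\le C\|a_H\|_{Q/k}\|b_H\|_{Q/l},
\]
with $C$ independent of $j$ and $\rho$. Letting $\rho\to0$ and using \eqref{uv}, we obtain \eqref{gain}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{blowdown}]
We fix a homogeneous basis of $H^*(M)$. By \eqref{top}, there is a point $x\in B_1$ where $\overline{[\Omega]}(x)\ne0$ and where Proposition~\ref{mult} holds for all pairs of basis elements. Then
\[
\Phi:H^*(M)\to H^*(\h),\qquad\Phi(c)=[\bar c(x)],
\]
is a homomorphism of graded algebras. A nonzero left invariant $N$-form is not exact, so $\Phi([\Omega])\neq0$. If $c\ne0$ is homogeneous, Poincar\'e duality on $M$ provides $c'$ with $cc'=[\Omega]$. Hence $\Phi(c)\Phi(c')\ne0$, and $\Phi$ is injective.
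\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Suppose that the bound fails for some $K$. Then there are $K$-quasiregular mappings on balls $B(x_j,10r_j)$ whose Jacobians have integrals over $B(x_j,r_j)$ tending to infinity. We apply Lemma~\ref{hunting} to each of them, and we carry the resulting ball to $B_1$ by a translation and a dilation. This gives a sequence as in Theorem~\ref{blowdown}, against the hypothesis on $H^*(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that there is no embedding, and let $f:\HH\to M$ be $K$-quasiregular. Theorem~\ref{local} gives $\int_\HH J_f\le A$. Moreover, $M$ has cohomology in some intermediate degree, since otherwise an embedding would exist. Proposition~\ref{gehring}, applied to $f\circ\delta_R$, then yields
\[
R^{1-Q/P}\,\|Df\|_{L^P(B_{2R})}\le C(KA)^{1/Q}\qquad\text{for all }R>0 .
\]
Since $P>Q$, letting $R\to\infty$ we get $Df=0$ almost everywhere. Thus $f$ is constant.
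\end{proof}

\section{Appendix}\label{appendix}

Here we prove the approximation result stated in the preliminaries. For mappings into Heisenberg groups, this use of mollification goes back to Dairbekov. The general Carnot case is in \cite{KMX1}.

\begin{proof}[Proof of Proposition~\ref{approx}]
We embed $M$ in a Euclidean space, take a smooth retraction $\pi$ of a neighbourhood of $M$ onto $M$, and set $\Theta=\pi^*\vartheta$. We fix $\varphi\in C_c^\infty(B_1)$ with integral one and $\varphi(-h)=\varphi(h)$. Then we define
\[
F_\rho=f\star\varphi_\rho,\qquad f_\rho=\pi\circ F_\rho .
\]
For $\rho<\rho_0$ small, these mappings are smooth on $U'$, and they converge uniformly to $f$.

Let $d_M$ be the Carnot--Carath\'eodory distance of $M$, and set
\[
G(x)=\sup_{\rho<\rho_0}\ \sup_{h\in B_1}\ \rho^{-1}d_M\big(f(x\,\delta_\rho h),f(x)\big).
\]
By Theorem~\ref{known}, we have $|Df|\in L^p$ near $\overline{U'}$ for some $p>Q$. Fix $Q<p_0<p$. Morrey's inequality bounds $G^{p_0}$ by a constant times the local maximal function of $|Df|^{p_0}$. Therefore $G\in L^p(U')\subset L^Q(U')$.

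We fix $x\in U'$ and write $y=f(x)$ and $v(h)=f(x\,\delta_\rho h)-y$. For $h\in B_1$ we have
\begin{equation}\label{v}
|v|\le C\rho\,G(x),\qquad|\Theta_y(v)|\le C\rho^2G(x)^2 .
\end{equation}
To see the second bound, we join $y$ to $y+v$ by a shortest horizontal curve $\gamma$ and integrate $\Theta_y(\dot\gamma)=(\Theta_y-\Theta_\gamma)(\dot\gamma)$. Differentiating the convolution at $x$, we get
\begin{equation}\label{F}
F_\rho-y=\int v\,\varphi,\qquad\rho\,X_iF_\rho=-\int v\,X_i^R\varphi,\qquad\rho^2ZF_\rho=-\int v\,Z\varphi .
\end{equation}
For any vector $W$ we have $\vartheta(Wf_\rho)=\Theta_{F_\rho}(WF_\rho)$, and $|\Theta_{F_\rho}-\Theta_y|\le C|F_\rho-y|$. Hence \eqref{v} and \eqref{F} give
\begin{equation}\label{dom}
|X_if_\rho|+\rho\,|Zf_\rho|\le CG,\qquad\rho^{-1}|\vartheta(X_if_\rho)|+|\vartheta(Zf_\rho)|\le CG^2 .
\end{equation}

Now let $x$ be a point of Pansu differentiability. A second order Taylor expansion of the chart $\Psi$ of Theorem~\ref{known} gives, uniformly in $h\in B_1$,
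\[
v(h)=\rho\,Df(x)h'+o(\rho),\qquad\Theta_y(v(h))=\rho^2g(h)+o(\rho^2).
\]
Here $g(h)=\mu(x)h_0+q(h')$ for some quadratic form $q$ on $V$. Since $\varphi$ is even, we have $F_\rho-y=o(\rho)$. The function $X_i^Rg$ is linear in $h'$, so that $\int\varphi\,X_i^Rg=0$, while $Zg=\mu(x)$. Integrating by parts in \eqref{F}, we find that at $x$
\begin{equation}\label{lim}
X_if_\rho\to Df\,X_i,\qquad\rho\,Zf_\rho\to0,\qquad\rho^{-1}\vartheta(X_if_\rho)\to0,\qquad\vartheta(Zf_\rho)\to\mu .
\end{equation}

Let $\alpha$ be a $k$-form with $1\le k\le n$. Then $(f_\rho^*\alpha)_H$ involves only the vectors $X_if_\rho$. By \eqref{dom} and \eqref{lim}, it is bounded by $CG^k$ and converges almost everywhere to $f^\#\alpha$.

Finally, let $\alpha=\vartheta\wedge\alpha'$ have degree $k>n$. By \eqref{dom} we have $|(f_\rho^*\alpha)_H|\le C\rho\,G^{k+1}$. The form $(f_\rho^*\alpha)_T$ equals $\vartheta(Zf_\rho)\,(f_\rho^*\alpha')_H$ plus terms with coefficients
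\[
\vartheta(X_if_\rho)\;\alpha'(Zf_\rho,X_{i_1}f_\rho,\dots,X_{i_{k-2}}f_\rho).
\]
All these expressions are bounded by $CG^{k+1}$. By \eqref{lim}, the first one converges almost everywhere to $\mu\,(Df)^*\alpha'$, and the others tend to zero. In both cases the dominated convergence theorem completes the proof.
\end{proof}

\end{document}
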